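\documentclass[DIV=13]{scrartcl}

\usepackage{amssymb, amsthm, mathtools, bbm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\zz}{{\mathbb{Z}}}
\newcommand{\ee}{{\mathbb{E}}}
\newcommand{\pp}{{\mathbb{P}}}
\newcommand{\oh}{{\mathcal{O}}}
\newcommand{\one}{{\mathbbm{1}}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\mean}[1]{\left\langle #1\right\rangle}
\newcommand{\acal}{\mathcal{A}}
\newcommand{\lcal}{\mathcal{L}}

\begin{document}
\title{\raggedright Fractal eigenvectors for critical random band matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\minisec{Abstract} We prove that the eigenvectors of real symmetric power-law random band matrices at the critical exponent are neither localized nor ergodic, for every fixed bandwidth. Their information dimension lies strictly between zero and one, and so does the level compressibility. The infinite-volume operator has purely singular continuous spectrum. The same results hold for the critical ultrametric ensemble.
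\bigskip

\section{Introduction} \label{sec:intro}
The resolvent $G(z) = (H-z)^{-1}$ of an $N \times N$ Wigner matrix concentrates on all scales above the eigenvalue spacing, which forces the eigenvectors to be flat~\cite{ESY}. Von Soosten and Warzel~\cite{vSW-Wigner} explained this dynamically. If the entries are generated by martingales, then $N^{-1}\tr G$ is nearly constant along the random characteristic
\begin{equation}\label{eq:oldchar} \dot z(t) = -N^{-1} \tr G(t,z(t)). \end{equation}
They had developed this method for models of the Anderson transition~\cite{vSW-RP, vSW-deloc}, and related flows now underlie the proofs of delocalization for random band matrices~\cite{YY, ER, FYY}. In all of these works the self-energy is self-averaging. This paper concerns the critical point of the transition, where it is not.

The standard example is the power-law random band matrix of Mirlin, Fyodorov, Dittes, Quezada, and Seligman~\cite{MFDQS}. Its entries are centered Gaussians, independent up to symmetry, with variances
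\begin{equation}\label{eq:prbm} S_{xy} = \frac{1 + \delta_{xy}}{1 + (|x-y|/b)^{2\alpha}}. \end{equation}
The transition is located at $\alpha = 1$, where the model is predicted to be critical for every bandwidth $b > 0$. The eigenvectors should then be multifractal, with dimensions strictly between $0$ and $1$, and the level statistics should lie strictly between those of Poisson and of Wigner--Dyson. These predictions rest on Levitov's resonance counting for $b \ll 1$, on a sigma model for $b \gg 1$, and on numerics in between~\cite{Levitov, ME, EM, BG}. They have also been made for the ultrametric ensemble of Fyodorov, Ossipov, and Rodriguez~\cite{FOR}. There $S_{xy}$ is proportional to $d(x,y)^{-2\alpha}$, where $d(x,y)$ is the length of the smallest dyadic block $[j2^n, (j+1)2^n)$, $n \geq 0$, that contains $x$ and $y$.

Rigorous results have stayed away from this regime. The ultrametric ensemble is localized for $\alpha > 1$ and delocalized for sufficiently slow decay~\cite{vSW-phase, vSW-deloc}. Fan, Yang, and Yin~\cite{FYY} proved the conjectured lower bounds on the localization length for the complex version of~\eqref{eq:prbm}. They include $\alpha = 1$, but only for $b \geq N^\varepsilon$, in which case the eigenvectors are flat. Fractal eigenvectors are known for the Rosenzweig--Porter model~\cite{vSW-RP}, whose coupling is tuned to a power of $N$, and multifractal ones for certain singular billiards~\cite{KU}. The purpose of this paper is to treat $\alpha = 1$ at an arbitrary fixed bandwidth.

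\begin{assumption}\label{assump} The matrix $H$ is real symmetric and indexed by $\Lambda = \{0, \dots, N-1\}$. Its entries are centered Gaussians, independent up to symmetry, whose variances satisfy
\[ \frac{1}{\kappa \, d(x,y)^2} \le S_{xy} \le \frac{\kappa}{(1 + |x-y|)^2}. \]
Here $\kappa \geq 1$ does not depend on $N$, and $|x-y|$ is the distance modulo $N$.
\end{assumption}

This covers~\eqref{eq:prbm} with $\alpha = 1$ and any $b$, on the interval or on the circle, and the critical ultrametric ensemble at any coupling. Let $\psi_j$ be the normalized eigenvectors of $H$ and $\lambda_j$ the eigenvalues. A localized vector is carried by entries with $|\psi(x)|^2 \approx 1$ and an ergodic one by entries with $|\psi(x)|^2 \approx N^{-1}$. Our main result states that almost all of the mass stays a power of $N$ away from both extremes. Unless stated otherwise, the constants $C, c > 0$ depend only on $\kappa$.

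\begin{theorem}\label{thm:main} For every $t \in (0,1)$ and all $N \geq N_0(t, \kappa)$,
\[ \frac{1}{N} \, \ee \sum_{j, x} |\psi_j(x)|^2 \, \one\left\{ |\psi_j(x)|^2 \notin [N^{-1+t}, N^{-t}] \right\} \le C t^{1/50}. \]
\end{theorem}

Thus, for every $\varepsilon > 0$, there is a $t > 0$ such that the following holds for large $N$ with probability at least $1-\varepsilon$. All but $\varepsilon N$ eigenvectors are within distance $\varepsilon$ of a vector that is supported on at most $N^{1-t}$ sites and whose entries are bounded by $N^{-t/2}$.

The predictions are usually phrased in terms of the fractal dimensions of an energy window $I \subset \rr$,
\[ D_q = \frac{1}{(1-q) \log N} \, \log \frac{\ee \sum_{\lambda_j \in I} \sum_x |\psi_j(x)|^{2q}}{\ee \, \#\{j : \lambda_j \in I\}}, \qquad q > 0. \]
They are non-increasing in $q$. The information dimension $D_1$ is defined by continuity and equals the mean Shannon entropy of the eigenvectors divided by $\log N$.

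\begin{corollary}\label{cor:dim} Suppose that $\ee \, \#\{j : \lambda_j \in I\} \geq \delta N$ for some fixed $\delta > 0$. Then there is a constant $c = c(\kappa, \delta) > 0$ such that
\[ c \le D_1 \le 1 - c \]
for all large $N$. Moreover, $\liminf_{N} D_q \geq 1 - 9q$ for $q < 1/9$. In particular, $D_q \le 1 - c$ for all $q \geq 1$, and no subsequential limit of $q \mapsto D_q$ is constant.
\end{corollary}

To describe the eigenvalues, we average the spectral form factor over times of order $N/s$,
\[ \chi_N(s) = \int_0^\infty \! 2\left(e^{-\tau} - e^{-2\tau}\right) \frac{1}{N} \, \ee \left| \tr e^{i \tau N H/s} \right|^2 d\tau. \]
This quantity only involves pairs of eigenvalues at microscopic distance. Its limit as $N \to \infty$ and then $s \to \infty$ is the level compressibility, averaged over the spectrum. The compressibility equals $1$ for Poisson statistics and $0$ for Wigner--Dyson statistics.

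\begin{theorem}\label{thm:chi} For all $s \geq C$,
\[ c \le \liminf_{N \to \infty} \chi_N(s) \le \limsup_{N \to \infty} \chi_N(s) \le 1 - c. \]
\end{theorem}

Our last result concerns infinite matrices with independent centered Gaussian entries.

\begin{theorem}\label{thm:sc} Let $H$ be real symmetric and indexed by $\zz$, with $S_{xy}$ a function of $|x-y|$ comparable to $(1+|x-y|)^{-2}$. Alternatively, let $H$ be indexed by $\mathbb{N}_0$, with $S_{xy}$ a function of $d(x,y)$ comparable to $d(x,y)^{-2}$. Then, almost surely, $H$ is essentially self-adjoint on the finitely supported vectors and its spectrum is purely singular continuous.
\end{theorem}

Part of the conjectured picture remains open. We do not prove that $D_q$ converges, that it is strictly decreasing, or that it stays positive for $q > 1$. The proof also uses time-reversal symmetry and does not cover complex entries.

The argument has two steps. The first, Theorem~\ref{thm:transport}, shows that wave packets spread at most linearly in time. The difficulty is that every dyadic hopping range contributes equally to the velocity, so that adding up the contributions loses a factor $\log N$. We remove this factor with a characteristic flow. Since the analogue of~\eqref{eq:oldchar} would be driven by the strongly fluctuating entries $G_{xx}$, we run Cauchy processes on the diagonal instead. By an observation going back to Lloyd~\cite{Lloyd}, their characteristics are straight lines. The Dirichlet form of the kernel $|G_{xy}|^2$ is a supermartingale along these lines. This is the infinitesimal form of the single-port comparison in OpenAI's work on the two-dimensional Anderson model~\cite{OpenAI}, which also contains a counterpart of our estimate~\eqref{eq:beta}.

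The Cauchy flow does not preserve the Gaussian law. However, on the relevant time scale, only its jumps of size $\sqrt{\log N}$ or more can be detected. The error from large jumps is handled in~\cite{OpenAI} by constructing rare resonant cells. We control it by averaging over one row of the matrix, in Lemma~\ref{lem:row}.

The second step concerns the hyperbolic derivative
\begin{equation}\label{eq:rdef} r_x(z) = \frac{\im z \, |G_{xx}^\prime(z)|}{\im G_{xx}(z)} \in [0,1], \end{equation}
a classical gauge for the regularity of a measure~\cite{AAN}. It is close to $0$ where the spectral measure of the site $x$ looks flat at resolution $\im z$, and close to $1$ where it looks like a single atom. At criticality, the noise on the spatial scale $1/\im z$ is just strong enough to move $r_x$ by an amount of order one, provided that the wave has not escaped. A small-ball estimate in the style of Malliavin calculus then keeps $r_x$ away from $0$ and $1$. Summing over scales produces the powers of $N$, and requires no independence between the scales.

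The paper is organized as follows. Section~\ref{sec:cauchy} introduces the Cauchy flow and Section~\ref{sec:transport} uses it to prove the transport bound. Section~\ref{sec:single} contains the estimate on $r_x$, from which we deduce the main results in Section~\ref{sec:proofs}.

\section{Characteristics of the Cauchy flow}\label{sec:cauchy}
From now on $N$ is large, $z = E + i\eta$ with $\eta > 0$, and $\|\cdot\|$ is the Euclidean norm of a vector or the Hilbert--Schmidt norm of a matrix. Imaginary parts are taken entrywise. We write
\[ u_x = \im G_{xx} = \eta \|G \delta_x\|^2. \]
For a random quantity $Z_x(z)$ and fixed $\eta$, we define the average
\[ \mean{Z} = \frac{1}{\pi N} \sum_x \int_\rr \! \ee \, Z_x(E + i\eta) \, dE. \]
The function $u_x/\pi$ is the Poisson integral of the spectral measure $\mu_x = \sum_j |\psi_j(x)|^2 \delta_{\lambda_j}$. Since $\ee \int \lambda^2 d\mu_x = \sum_y S_{xy} \le C$, we have
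\begin{equation}\label{eq:tail} \mean{u} = 1, \qquad \mean{u \, \one\{|E| > K\}} \le C/K \quad \text{for } \eta \le 1. \end{equation}

Fix a site $x$ and let $v = H_{xx}$. Let $h$ be the $x$-th column of $H$ with its diagonal entry set to zero. Let $G^{(x)}$ be the resolvent of the minor without the site $x$, extended by zeros. The Schur complement formula reads
\begin{equation}\label{eq:schur} G = G^{(x)} + \zeta \, g g^T, \qquad g = \delta_x - G^{(x)} h, \qquad \zeta = G_{xx} = \frac{1}{v - w}, \qquad w = z + h^T G^{(x)} h. \end{equation}
Here $g$ and $w$ do not depend on $v$, and $\im w = \eta \|g\|^2$. We suppress their dependence on $x$.

The generator of the Cauchy process is
\[ \acal \varphi(v) = \frac{1}{2\pi} \int_\rr \! \frac{\varphi(v+t) + \varphi(v-t) - 2\varphi(v)}{t^2} \, dt. \]
Let $\acal_x$ denote its action on the variable $H_{xx}$ and set
\[ \lcal = \sum_x \acal_x - \partial_\eta. \]
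At time $t$, the Cauchy semigroup maps $(v-w)^{-1}$ to $(v - w - it)^{-1}$. Hence $\acal_x G = i G \delta_x \delta_x^T G$, and therefore $\lcal G = 0$. In other words, the resolvent is a martingale along the characteristic $\dot\eta = -1$.

Its quadratic variation is explicit, because $\zeta(v+t) - \zeta(v) = -t \zeta(v) \zeta(v+t)$ and
\[ \frac{1}{\pi} \int \! |\zeta(v+t)|^2 \, dt = \frac{1}{\im w}, \qquad \int \! \zeta(v+t)^2 \, dt = 0. \]
For every complex linear map $T$ from matrices to a Hilbert space, this gives
\begin{equation}\label{eq:carre} \lcal \, \|T(G)\|^2 = \sum_x \frac{\|T(G \delta_x \delta_x^T G)\|^2}{u_x}, \qquad \lcal \, (\tr G)^2 = 0. \end{equation}

To use these identities, we need to know how far the Gaussian law is from being invariant under the flow. The answer involves the threshold
\[ R = \left( \frac{\log N}{10 \kappa} \right)^{1/2}. \]

\begin{theorem}\label{thm:invariance} There are real functions $\nu_x$ with
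\begin{equation}\label{eq:nu} \int \! \nu_x = 0, \qquad \int \! |\nu_x| \le \frac{C}{R}, \qquad \left| \int \! \frac{\nu_x(v)}{v - w} \, dv \right| \le \frac{C}{R^2 + |w|^2} \quad (\im w > 0), \end{equation}
such that every bounded function $F(H)$ with two bounded derivatives satisfies
\[ \left| \sum_x \ee \, \acal_x F - \sum_x \ee \int \! F|_{H_{xx} = v} \, \nu_x(v) \, dv \right| \le C N^{11/20} \left(\ee F^2\right)^{1/2}. \]
\end{theorem}
\begin{proof}
Let $p$ be the density of $H_{xx}$. The function $\acal p$ is even, has integral zero, and satisfies $|\acal p| \le C(1+|v|)^{-2}$ and $|(\acal p)^\prime| \le C(1+|v|)^{-3}$. Let $\theta \geq 0$ be an even smooth cutoff that is supported in $[-1,1]$ and equals one on $[-1/2,1/2]$. We set
\[ \nu(v) = \left(1 - \theta(v/R)\right) \acal p(v) - \beta \, \theta(v/R), \]
where $\beta = \oh(R^{-2})$ is chosen so that $\int \nu = 0$. Then
\begin{equation}\label{eq:nusmooth} |\nu(v)| \le C (R + |v|)^{-2}, \qquad |\nu^\prime(v)| \le C (R+|v|)^{-3}. \end{equation}
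Splitting the Stieltjes transform of $\nu$ at $|v - \re w| = R$ bounds it by
\[ 2R \|\nu^\prime\|_\infty + \pi \|\nu\|_\infty + \|\nu\|_1/R \le C R^{-2}. \]
If $|w| > R$, we write $\nu = \nu_1 + \nu_2$ with $\nu_1 = \theta(2v/|w|) \nu$. The function $\nu_2$ satisfies~\eqref{eq:nusmooth} with $|w|$ in place of $R$, so its transform is $\oh(|w|^{-2})$. Since $\nu_1$ is even and $\int \nu_1 = -\int \nu_2 = \oh(|w|^{-1})$, we also have
\[ \int \! \frac{\nu_1(v)}{v-w} \, dv = -\frac{1}{w} \int \! \nu_1 + \frac{1}{w} \int \! \frac{v^2 \nu_1(v)}{v^2 - w^2} \, dv = \oh(|w|^{-2}). \]
This proves~\eqref{eq:nu} for $\nu_x = \nu$.

Now let $k_x = (\acal p - \nu)/p$. Since $\acal$ is symmetric, the difference to be estimated equals $\ee [ F \sum_x k_x(H_{xx}) ]$. The variables $k_x(H_{xx})$ are independent and centered. The function $\acal p - \nu$ has bounded $L^2$-norm and is supported in $[-R,R]$, where $1/p \le C e^{\kappa R^2/2} = C N^{1/20}$. Thus each variance is at most $C N^{1/20}$, and the Cauchy--Schwarz inequality completes the proof.
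\end{proof}

We will apply Theorem~\ref{thm:invariance} to energy integrals of quadratic expressions in $G$. For fixed $N$ and $\eta$, the integrands and their derivatives are bounded by a multiple of $\|G\|^2$, whose energy integral does not depend on $H$. This justifies the exchanges of derivatives and integrals below.

Two further tools will be needed. The first is a moment bound, proved by the rank-one argument of Combes, Germinet, and Klein~\cite{CGK}. It relies on the spectral averaging estimate
\begin{equation}\label{eq:wegner} \ee_{H_{xx}} u_x = \int \! p(v) \, \frac{\im w}{|v-w|^2} \, dv \le C. \end{equation}

\begin{lemma}\label{lem:moments} For $B \subset \Lambda$, the variable $X = \eta \sum_{x \in B} u_x$ satisfies $\ee X^3 \le C (1 + \eta |B|)^2 \, \ee X$.
\end{lemma}
\begin{proof}
By~\eqref{eq:schur}, replacing $G$ by $G^{(x)}$ changes $X$ by at most $\eta |\zeta| \|g\|^2 \le 1$. Together with~\eqref{eq:wegner}, this gives
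\[ \ee \, X \varphi(X) = \eta \sum_{x \in B} \ee \, u_x \varphi(X) \le C \eta |B| \, \ee \, \varphi(X+2) \]
for every non-decreasing $\varphi \geq 0$. Applying this twice yields
\[ \ee \, X (X-4)_+^2 \le C \eta |B| \, \ee \, X (X-2)_+ \le C (\eta |B|)^2 \, \ee X. \]
It remains to use $X^2 \le 2(X-4)_+^2 + 32$.
\end{proof}

The second tool is Gaussian integration by parts~\cite[Section 1.3]{Nualart}. Let $(\gamma_e)$ be a finite family of independent standard Gaussians. Let $\Psi$ and $Y_e$ be bounded functions of $\gamma$ with bounded derivatives and values in a Euclidean space. Then the divergence $\operatorname{div} Y = \sum_e (\gamma_e Y_e - \partial_e Y_e)$ satisfies
\begin{equation}\label{eq:ibp} \ee \, \Psi \cdot \operatorname{div} Y = \ee \sum_e \partial_e \Psi \cdot Y_e, \qquad \ee \| \operatorname{div} Y \|^2 \le \ee \sum_e \|Y_e\|^2 + \ee \sum_{e, e^\prime} \|\partial_{e^\prime} Y_e\|^2. \end{equation}

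\section{The transport bound}\label{sec:transport}
The number $\frac{\eta}{\pi} \int |G_{xy}|^2 \, dE$ is the probability that a particle started at $x$ is found at $y$ after an exponential time with mean $1/(2\eta)$. The next theorem says that it typically travels no further than a multiple of $1/\eta$.

\begin{theorem}\label{thm:transport} For all $\eta \le N^{-3/5}$ and $\ell \geq 1$,
\[ \Big\langle \eta \sum_{y : |x-y| \geq \ell} |G_{xy}|^2 \Big\rangle \le \frac{C}{\eta \ell}. \]
\end{theorem}
\begin{proof}
We may assume that $1/\eta \le \ell \le N/2$. Let $f$ be a real function on $\Lambda$, viewed as a diagonal matrix, with
\begin{equation}\label{eq:f} |f_x| \le 1, \qquad |f_x - f_y| \le 4\pi |x-y|/\ell. \end{equation}
We set
\[ F = \frac{\eta}{\pi N} \int \! \|[f,G]\|^2 \, dE \le 4, \qquad P(\eta) = \ee F. \]
It suffices to prove $P(\eta) \le C/(\eta \ell)$. Indeed, take $f_x = \cos(2\pi j x/N + \vartheta)$ and average over $\vartheta \in [0,2\pi]$ and $1 \le j \le \lceil N/\ell \rceil$. The mean of $(f_x - f_y)^2$ is then at least $1/2$ whenever $|x-y| \geq \ell$.

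Lemma~\ref{lem:apriori} below gives the required bound when $\eta \ell \geq \log^2 N$. We propagate it to smaller $\eta$ along the characteristics. For a site $x$, let $\tilde f = f - f_x$ and $\phi = G \delta_x$. Since
\[ \| [f, \phi \phi^T] \|^2 = 2 \|\phi\|^2 \|\tilde f \phi\|^2 - 2 |\phi^* \tilde f \phi|^2 \le \frac{2 u_x}{\eta} \|\tilde f \phi\|^2, \]
the identity~\eqref{eq:carre} shows that $\lcal \|[f,G]\|^2 \le 2 \eta^{-1} \|[f,G]\|^2$. This means that $\lcal(\eta F) \le 0$, so
\begin{equation}\label{eq:super} \partial_\eta (\eta P) \geq \eta \sum_x \ee \, \acal_x F. \end{equation}

To estimate the right side, we claim that
\begin{equation}\label{eq:beta} \eta \|[f,G]\|^2 = \eta \|[f,G^{(x)}]\|^2 + \re (\beta \zeta), \qquad |\beta| \le 10 \|\tilde f g\|^2, \end{equation}
where $\beta$ does not depend on $H_{xx}$. We insert~\eqref{eq:schur} and expand the square. Since $\eta |\zeta|^2 = \im \zeta/\|g\|^2$, the quadratic term equals $\im \zeta$ times a coefficient of size at most $2\|\tilde f g\|^2$. The cross term is the real part of $2 \eta \zeta$ times
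\[ \sum_{a,y} \overline{G^{(x)}_{ay}} \, g_a g_y (\tilde f_a - \tilde f_y)^2 = 2 (\tilde f^2 g)^T \, \overline{G^{(x)}} g - 2 (\tilde f g)^T \, \overline{G^{(x)}} \tilde f g. \]
The Ward identity gives $\overline{G^{(x)}} g = \eta^{-1} \im g$, so each term on the right has modulus at most $2\eta^{-1} \|\tilde f g\|^2$. This proves~\eqref{eq:beta}.

Combining~\eqref{eq:super} and~\eqref{eq:beta} with Theorem~\ref{thm:invariance}, we obtain
\[ \partial_\eta(\eta P) \geq - C \mean{ \frac{\eta \|\tilde f g\|^2}{R^2 + |w|^2} } - C \eta N^{11/20}. \]
By Lemma~\ref{lem:row} below,
\[ \ee \, \frac{\eta \|\tilde f g\|^2}{R^2 + |w|^2} \le \frac{C}{R} \sum_{a, y} S_{xa} \left( (f_y - f_a)^2 + (f_a - f_x)^2 \right) \eta \, \ee |G_{ya}|^2. \]
We sum over $x$, using $\sum_x S_{xa} \le C$ and $\sum_x S_{xa} (f_a - f_x)^2 \le C/\ell$, and arrive at
\[ \partial_\eta (\eta P) \geq - \frac{C}{R} \left(P + \frac{1}{\ell}\right) - C \eta N^{11/20}. \]
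Let $\mathcal{D}(\eta) = 1 + \eta \ell P(\eta)$ and $\eta_1 = \ell^{-1} \log^2 N \le N^{-3/5} \log^2 N$. On $[1/\ell, \eta_1]$, the last inequality implies $\eta \mathcal{D}^\prime \geq - C \mathcal{D}/R$. Gr\"onwall's inequality therefore yields
\[ \mathcal{D}(\eta) \le (\log^2 N)^{C/R} \, \mathcal{D}(\eta_1) \le C \]
on this interval, because $R \geq c \sqrt{\log N}$.
\end{proof}

It remains to prove the two lemmas. The first treats each hopping range separately.

\begin{lemma}\label{lem:apriori} If $f$ satisfies~\eqref{eq:f}, then for all $\eta > 0$
\[ P(\eta) \le \frac{C}{\eta \ell} + \frac{C \log^2 N}{(\eta \ell)^2}. \]
\end{lemma}
\begin{proof}
For a random matrix $J$, define the norm
\[ |J|_\eta^2 = \frac{\eta^3}{\pi N} \int \! \ee \|GJG\|^2 \, dE = \frac{1}{N} \, \ee \sum_{j,k} \frac{2 \eta^2 \, |\psi_j^T J \psi_k|^2}{(\lambda_j - \lambda_k)^2 + 4\eta^2}. \]
It is increasing in $\eta$, and $P(\eta) = \eta^{-2} |[H,f]|_\eta^2$.

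For a pair $e = \{x,y\}$ let $\Delta_e = \delta_x \delta_y^T + \delta_y \delta_x^T$ and $A_e = [\Delta_e, f]$, and write $H_{xy} = \sqrt{S_e} \, \gamma_e$. Then $[H,f] = \sum_L J_L$, where $L \le N$ runs over the powers of two and $J_L = \sum_e \sqrt{S_e} \, \gamma_e A_e$ collects the pairs with $L \le |x-y| < 2L$. With $d_L = \min\{1, L/\ell\}$, we will show that
\begin{equation}\label{eq:golden} |J_L|_\eta^2 \le C d_L^2 \, \eta/L \qquad \text{if } \eta L \geq 1. \end{equation}
For $\eta L < 1$, monotonicity then gives $|J_L|_\eta \le |J_L|_{1/L} \le C/\ell$. Summing over $L$ yields $|[H,f]|_\eta \le C \sqrt{\eta/\ell} + C \ell^{-1} \log N$, which is the claim.

To prove~\eqref{eq:golden}, let $e, e^\prime$ run over the pairs in $J_L$ and put $Y_e = \sqrt{S_e} \, G A_e G$. Then
\[ G J_L G = \operatorname{div} Y + \sum_e \partial_e Y_e. \]
Let $\rho_x = L^{-1} \sum_{|y-x| < 2L} u_y$. Using $S_e \le \kappa L^{-2}$ and the Ward identity, we find
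\[ \sum_e \|Y_e\|^2 \le \frac{C d_L^2}{L \eta^2} \sum_x u_x \rho_x, \qquad \sum_{e,e^\prime} \|\partial_{e^\prime} Y_e\|^2 \le \frac{C d_L^2}{L^2 \eta^2} \sum_{a,x} \rho_a |G_{ax}|^2 \rho_x \le \frac{C d_L^2}{L^2 \eta^3} \sum_x u_x \rho_x^2. \]
In the remaining term the diagonal entries of $G$ cancel, because $\Delta_e G A_e + A_e G \Delta_e = 2 G_{xy} A_e$. Hence
\[ \Big\| \sum_e \partial_e Y_e \Big\|^2 \le \frac{4}{\eta^4} \Big\| \sum_e S_e G_{xy} A_e \Big\|^2 \le \frac{C d_L^2}{L^4 \eta^5} \sum_x u_x. \]
By~\eqref{eq:ibp} and $\eta L \geq 1$, it follows that $|J_L|_\eta^2 \le C d_L^2 \, \eta L^{-1} \mean{u (1 + \rho^2)}$. Finally, we divide the circle into at most $2N/L$ arcs of length at most $L$, all but one of length exactly $L$. Applying Lemma~\ref{lem:moments} to their $2L$-neighborhoods shows that $\mean{u \rho^2} \le C$.
\end{proof}

The second lemma bounds the effect of the large jumps by the transport kernel itself, with a small factor. Its proof works for every realization of the minor.

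\begin{lemma}\label{lem:row} In the notation of~\eqref{eq:schur}, every site $y \neq x$ satisfies
\[ \ee \, \frac{|g_y|^2}{R^2 + |w|^2} \le \frac{C}{R} \sum_{a \neq x} S_{xa} \, \ee |G_{ya}|^2. \]
\end{lemma}
\begin{proof}
We condition on $G^{(x)}$ and write $h_a = \sqrt{S_{xa}} \, \gamma_a$ with a standard Gaussian vector $\gamma \in \rr^{N-1}$. For $a, a^\prime \neq x$, define
\[ o_a = \sqrt{S_{xa}} \, G^{(x)}_{ya}, \qquad o^\prime_a = \sqrt{S_{xa}} \, G_{ya}, \qquad M_{aa^\prime} = \sqrt{S_{xa} S_{xa^\prime}} \, G^{(x)}_{aa^\prime}. \]
By~\eqref{eq:schur},
\[ g_y = - o^T \gamma, \qquad w = z + \gamma^T M \gamma, \qquad o^\prime = o + \zeta \, (o^T \gamma) M \gamma. \]
Choose a real plane containing $\re o$ and $\im o$. The projection of $\gamma$ onto this plane can be written as $tn$, where $n$ is a uniform unit vector and $t \in \rr$ is independent with density $\frac{1}{2} |t| e^{-t^2/2}$. We also condition on $n$ and on the orthogonal component of $\gamma$. Then
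\[ v - w = Q(t) = Q_0 + Q_1 t + Q_2 t^2, \]
where $Q_0 - v$, $Q_1$, and $Q_2$ are constants. Since $Q^\prime(t) = -2 n^T M \gamma$, we have
\[ |g_y| = |t| \, |o^T n|, \qquad \|o^\prime\| \geq |n^T o^\prime| = \left| \frac{Q_0 + Q_1 t/2}{Q(t)} \right| |o^T n|. \]
The event that $|v| \le 3$ and $|Q_0| \geq 1$ has probability at least $c$ and is independent of $t$. On this event, $R^2 + |Q|^2 \le 3(R^2 + |w|^2)$. As $g_y$ and $w$ do not depend on $v$, it suffices to show that
\begin{equation}\label{eq:scalar} \ee_t \, \frac{t^2}{R^2 + |Q(t)|^2} \le \frac{C}{R} \, \ee_t \left| \frac{Q_0 + Q_1 t/2}{Q(t)} \right|^2 \qquad \text{if } |Q_0| \geq 1. \end{equation}

Let $\tau$ be the largest number in $(0,1]$ with $|Q_2| \tau^2 \le 2(|Q_0| + |Q_1| \tau)$. For $|t| \le \tau$ we have $|Q(t)| \le 3(|Q_0| + |Q_1| \tau)$, whereas
\[ \int_{-\tau}^{\tau} \! |Q_0 + Q_1 t/2|^2 \, |t| \, dt = \tau^2 |Q_0|^2 + \tau^4 |Q_1|^2/8. \]
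So the expectation on the right of~\eqref{eq:scalar} is at least $c \tau^2$. If $\tau = 1$, we are done, because the left side is at most $2/R^2$. If $\tau < 1$, then
\[ |Q(t)| \geq |Q_2| t^2/2 \geq t^2/\tau^2 \qquad \text{for } |t| \geq \tau. \]
Since $R^2 + |Q|^2 \geq \max\{R^2, R|Q|\}$, the integrand on the left is then at most $\tau^2/R$ for every $t$.
\end{proof}

\section{Fluctuations on a single scale}\label{sec:single}
We now show that the hyperbolic derivative~\eqref{eq:rdef} stays away from both of its extreme values.

\begin{theorem}\label{thm:single} If $\varepsilon \in (0,1)$ and $(\varepsilon N)^{-1} \le \eta \le N^{-3/5}$, then
\[ \mean{u \, \one\{r \le \varepsilon\}} + \mean{u \, \one\{r \geq 1 - \varepsilon^2\}} \le C \varepsilon^{1/20}. \]
\end{theorem}
\begin{proof}
We may assume that $\varepsilon$ is small. Let $L \le N$ be the power of two for which
\[ m = \eta L \in [\varepsilon^{-1/5}, 2\varepsilon^{-1/5}). \]
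The dyadic blocks of length $L$ divide $\Lambda$ into at most $2N/L$ pieces. For a site $x$, let $B$ be the piece containing $x$, let $\phi = G \delta_x$, and define
\[ X = \eta \sum_{y \in B} u_y, \qquad \tilde X = \eta^2 \| (\im G) \one_B \|^2. \]
Since $G^\prime_{xx} = \phi^T \phi$, the two quantities
\[ F_1 = \frac{\phi^T \phi}{\|\phi\|^2}, \qquad F_2 = \frac{\im (\phi \phi^*)}{\|\phi\|^2} \]
satisfy $|F_1| = r_x$ and $\|F_2\|^2 = (1 - r_x^2)/2 \le 1 - r_x$. It is thus enough to bound $\mean{u \, \one\{\|F\| \le \varepsilon\}}$ for $F \in \{F_1, F_2\}$.

The lower bound in Assumption~\ref{assump} allows us to write
\[ H = H^0 + \sigma \sum_{e \in B \times B} \gamma_e \Delta_e, \qquad \sigma^2 = \frac{1}{4 \kappa L^2}, \]
where $\Delta_{(a,y)} = \delta_a \delta_y^T + \delta_y \delta_a^T$ and the $\gamma_e$ are standard Gaussians, independent of each other and of $H^0$. Let $\nabla$ be the gradient with respect to $\gamma$. We consider the event
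\[ \mathcal{G} = \left\{ \|\one_{B^c} \phi\| \le \|\phi\|/8, \quad X \le m^2, \quad \tilde X \geq 2 \right\}. \]
It says that the wave stays in $B$, and that $B$ carries neither too many nor too few levels near $E$. Lemmas~\ref{lem:good}, \ref{lem:smallball}, and~\ref{lem:gradient} below give
\[ \mean{u \, \one\{\|F\| \le \varepsilon\}} \le \mean{u \one_{\mathcal{G}^c}} + C m^2 \mean{u \, \|\nabla F\|^2 \, \one\{\|F\| \le \varepsilon\}} \le C m^{-1/4} + C \varepsilon m^4, \]
which is at most $C \varepsilon^{1/20}$.
\end{proof}

The three lemmas use the notation of this proof.

\begin{lemma}\label{lem:good} We have $\mean{u X^2} \le C m^2$ and $\mean{u \one_{\mathcal{G}^c}} \le C m^{-1/4}$.
\end{lemma}
\begin{proof}
Since $\sum_{x \in B} u_x X^2 = X^3/\eta$, the first bound follows from Lemma~\ref{lem:moments}. It implies $\mean{u \, \one\{X > m^2\}} \le C m^{-2}$.

The sites within distance $\ell = L/\sqrt{m}$ of another piece make up a fraction at most $C/\sqrt{m}$ of $\Lambda$, and $\int u_x \, dE = \pi$ for each of them. Applying Theorem~\ref{thm:transport} to the remaining sites, we get
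\[ \mean{u \, \one\{ \|\one_{B^c} \phi\| > \|\phi\|/8 \}} \le 64 \mean{\eta \|\one_{B^c} \phi\|^2} \le C/\sqrt{m}. \]

For the last condition, let $K = m^{1/4}$. By~\eqref{eq:tail}, we may restrict to $|E| \le K$ at a cost $C/K$. Removing the eigenvalues with $|\lambda_j - z| > K \eta$ from the spectral decomposition of $u_x$ also costs $C/K$. Because
\[ \tilde X = \sum_j \|\one_B \psi_j\|^2 \frac{\eta^4}{|\lambda_j - z|^4}, \]
the other eigenvalues contribute at most $K^2 \tilde X/\eta$ to $\sum_{x \in B} u_x$. Summing over the pieces gives
\[ \big\langle u \, \one\{\tilde X < 2\} \big\rangle \le \frac{C}{K} + \frac{C K^3}{\eta L} \le C m^{-1/4}. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:smallball} We have $\mean{u \, \|\nabla F\|^2 \, \one\{\|F\| \le \varepsilon\}} \le C \varepsilon m^2$.
\end{lemma}
\begin{proof}
For every vector $\xi$, the Ward identity gives
\begin{equation}\label{eq:step} \sum_e \| \sigma G \Delta_e \xi \|^2 \le 4 \sigma^2 \eta^{-2} X \|\xi\|^2 \le X \|\xi\|^2. \end{equation}
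Since $\partial_e \phi = -\sigma G \Delta_e \phi$, this implies $\|\nabla \phi\|^2 \le X \|\phi\|^2$ and $\|\nabla^2 \phi\|^2 \le 4 X^2 \|\phi\|^2$. As a function of $\phi$, the quantity $F$ is a bounded real-quadratic map divided by $\|\phi\|^2$. Its first two derivatives are therefore bounded by $C/\|\phi\|$ and $C/\|\phi\|^2$, uniformly in the dimension. By the chain rule,
\[ \|\nabla \sqrt{u}\|^2 \le u X, \qquad \|\nabla F\|^2 \le C X, \qquad \|\nabla^2 F\|^2 \le C X^2. \]

The map $T(F) = F (1 + \|F\|^2/\varepsilon^2)^{-1/2}$ is bounded by $\varepsilon$. Its derivative is a positive symmetric operator, which is at least $2^{-3/2}$ when $\|F\| \le \varepsilon$. We take $\Psi = \sqrt{u} \, T(F)$ and $Y_e = \sqrt{u} \, \partial_e F$, so that
\[ \sum_e \partial_e \Psi \cdot Y_e \geq c \, u \|\nabla F\|^2 \, \one\{\|F\| \le \varepsilon\} - C \varepsilon u X. \]
On the other hand,~\eqref{eq:ibp} yields
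\[ \ee \sum_e \partial_e \Psi \cdot Y_e \le \varepsilon \, (\ee u)^{1/2} \left( \ee \|\operatorname{div} Y\|^2 \right)^{1/2} \le C \varepsilon \, \ee \, u (1 + X^2). \]
We now sum over $x$, integrate over $E$, and use Lemma~\ref{lem:good}.
\end{proof}

\begin{lemma}\label{lem:gradient} On the event $\mathcal{G} \cap \{\|F\| \le \varepsilon\}$ we have $\|\nabla F\| \geq c/m$.
\end{lemma}
\begin{proof}
Differentiating the denominator of $F$ produces a term of norm at most $2 \varepsilon \sqrt{X} \le C m^{-4}$. It therefore suffices to differentiate the numerator.

For $F_1$, let $\xi = G \phi$. Then $\partial_{(a,y)} (\phi^T \phi) = -2\sigma (\phi_a \xi_y + \phi_y \xi_a)$, and
\[ \sum_{a, y \in B} |\phi_a \xi_y + \phi_y \xi_a|^2 = 2 \|\one_B \phi\|^2 \|\one_B \xi\|^2 + 2 |\phi^* \one_B \xi|^2. \]
The Ward identity gives $2 i \eta \, \phi^* \xi = \phi^T \phi - \|\phi\|^2$. Since $|F_1| \le 1/4$ and $\|\xi\| \le \|\phi\|/\eta$, we obtain
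\[ |\phi^* \one_B \xi| \geq \frac{3 \|\phi\|^2}{8 \eta} - \|\one_{B^c} \phi\| \|\xi\| \geq \frac{\|\phi\|^2}{4\eta}. \]
Thus $\|\nabla (\phi^T \phi)\|/\|\phi\|^2 \geq c \sigma/\eta \geq c/m$.

For $F_2$, write $\phi/\|\phi\| = e^{i\vartheta}(\alpha + i \beta)$ with orthogonal real vectors satisfying $\|\beta\| \le \|\alpha\|$. Then $\|\alpha\|^2 \geq 1/2$ and $\|\beta\|^2 \le 2 \|\alpha\|^2 \|\beta\|^2 = \|F_2\|^2 \le \varepsilon^2$. By~\eqref{eq:step}, dropping $\beta$ changes the gradient by at most $C \varepsilon \sqrt{X} \le C m^{-4}$. What remains has the components
\[ -\sigma \left( \xi_e \alpha^T - \alpha \xi_e^T \right), \qquad \xi_e = (\im G) \Delta_e \alpha. \]
With $\Pi$ denoting the projection onto $\alpha^\perp$, its squared norm is
\[ 2 \sigma^2 \|\alpha\|^2 \sum_e \|\Pi \xi_e\|^2 \geq 2 \sigma^2 \|\one_B \alpha\|^2 \, \|\Pi (\im G) \one_B\|^2 \geq \frac{c \sigma^2}{\eta^2} (\tilde X - 1) \geq \frac{c}{m^2}. \]
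Here we used that $\|\one_B \alpha\|^2 \geq 1/4$, that $1 - \Pi$ has rank one, and that $\im G$ has operator norm at most $1/\eta$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}
Theorem~\ref{thm:single} concerns energies that are sampled from the smoothed spectral measure. We first transfer it to the measure itself. Let $\mu$ be a probability measure, and define $u$ and $r$ from its Stieltjes transform. A direct computation gives
\[ u^2 (1 - r^2) = 2 \eta^4 \iint \frac{(\lambda - \lambda^\prime)^2}{|\lambda - z|^4 |\lambda^\prime - z|^4} \, d\mu(\lambda) \, d\mu(\lambda^\prime). \]
Hence $1 - r$ changes by at most a constant factor when $E$ moves by at most $\eta$. The Poisson kernel gives mass $1/2$ to $[-\eta,\eta]$, so for all $s > 0$
\begin{equation}\label{eq:transfer} \mu \{ \lambda : 1 - r(\lambda + i\eta) \le s \} \le \frac{2}{\pi} \int \! u \, \one\{1 - r \le C s\} \, dE. \end{equation}

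\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $t$ is small. We use the scales $\eta \in \mathcal{J} = [N^{-9/10}, N^{-3/5}]$ with the measure $d\eta/\eta$, whose total mass is $\frac{3}{10} \log N$.

We begin with the large entries. At $z = \lambda_j + i\eta$ we have
\[ |\psi_j(x)|^2 \le \eta u_x \le 1, \qquad \eta \, \partial_\eta \log (\eta u_x) \geq 1 - r_x. \]
If $|\psi_j(x)|^2 > N^{-t}$, then the integral of $1 - r_x$ over $\mathcal{J}$ is at most $t \log N$. Consequently, $1 - r_x \le 7t$ on at least half of $\mathcal{J}$. By Markov's inequality,~\eqref{eq:transfer}, and Theorem~\ref{thm:single}, these entries contribute at most
\[ 4 \sup_{\eta \in \mathcal{J}} \mean{u \, \one\{1 - r \le C t\}} \le C t^{1/40}. \]

For the small entries, we first find a scale on which $u$ is typically large. Let $T = 3t \log N$ and define a concave function by $\varphi(0) = 0$ and $\varphi^\prime(u) = (1 + u^{1/T})^{-1}$. It satisfies $0 \le \varphi(u) \le u$, and $-u \varphi^{\prime\prime}(u) \geq c/T$ for $|\log u| \le T$. Let $\Phi(\eta) = \mean{\varphi(u)} \in [0,1]$. Since $u_x$ is harmonic, the Laplacian of $\varphi(u_x)$ equals $\varphi^{\prime\prime}(u_x) |G_{xx}^\prime|^2$. Integrating over $E$ gives
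\[ \eta^2 \Phi^{\prime\prime}(\eta) = \mean{\varphi^{\prime\prime}(u) \, u^2 r^2}. \]
Thus $\Phi$ is concave and non-negative on $(0,\infty)$, which implies $0 \le \Phi - \eta \Phi^\prime \le 1$. The derivative of this expression is $-\eta \Phi^{\prime\prime}$, so
\[ \int_0^\infty \! \mean{u r^2 \, \one\{|\log u| \le T\}} \frac{d\eta}{\eta} \le C T. \]
We fix an $\eta \in \mathcal{J}$ at which the average in the integrand is at most $Ct$. Theorem~\ref{thm:single} with $\varepsilon = t^{2/5}$ yields
\[ \mean{u \, \one\{|\log u| \le T\}} \le C t/\varepsilon^2 + C \varepsilon^{1/20} \le C t^{1/50}. \]
Moreover, $\mean{u \, \one\{u < N^{-3t}\}} \le C N^{-t}$ by~\eqref{eq:tail} with $K = N^t$. Hence $\mean{u \, \one\{u \le N^{3t}\}} \le C t^{1/50}$ for large $N$.

Let $u^\flat_x$ be the part of $u_x$ that comes from the eigenvectors with $|\psi_j(x)|^2 < N^{-1+t}$. The contribution of the small entries is exactly $\langle u^\flat \rangle$. With $\bar u = N^{-1} \im \tr G$, we have $u_x^\flat \le \min\{u_x, N^t \bar u\}$, and therefore
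\[ \langle u^\flat \rangle \le \mean{u \, \one\{u \le N^{3t}\}} + N^{-2t} \mean{u \bar u}. \]
Lemma~\ref{lem:moments} with $B = \Lambda$ shows that
\begin{equation}\label{eq:ubar} \mean{u \bar u}^2 \le \mean{u \bar u^2} \le C \qquad \text{if } \eta N \geq 1, \end{equation}
which completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Sample $(H,j,x)$ with weight proportional to $\one\{\lambda_j \in I\} |\psi_j(x)|^2$. Denote the resulting expectation by $\ee^*$ and let $W = |\psi_j(x)|^2$. Then $D_1 \log N = \ee^* \log(1/W)$. By Theorem~\ref{thm:main}, there is a $t = t(\kappa,\delta) > 0$ such that $W \in [N^{-1+t}, N^{-t}]$ with probability at least $1/2$. Since $W \le 1$ and $\ee^* \log_+ \frac{1}{NW} \le \ee^* \frac{1}{NW} \le 1$, we conclude that
\[ \frac{t}{2} \le D_1 \le 1 - \frac{t}{2} + \frac{1}{\log N}. \]

For the bound at small $q$, fix $x$. Let $O$ be the rotation by the angle $N^{-4}$ in the plane spanned by $\delta_x$ and an independent uniform unit vector $n \perp \delta_x$. For every fixed unit vector $\psi$, the symmetry of $n$ gives $|(O^T \psi)(x)|^2 \geq c N^{-9}$ with probability at least $c$.

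The covariance operator of $H$ acts on a space of dimension at most $N^2$ and has spectrum in $[c N^{-2}, C]$. Conjugating $H$ by $O$ changes it by at most $C N^{-4}$ in operator norm. By Pinsker's inequality, the laws of $H$ and $O^T H O$ therefore differ by at most $C/N$ in total variation. The two matrices have the same eigenvalues, so
\[ \pp \left( \lambda_j \in I, \ |\psi_j(x)|^2 \geq c N^{-9} \right) \geq c \, \pp(\lambda_j \in I) - C/N. \]
Summing over $j$ and $x$ gives $N^{(1-q) D_q} \geq c N^{1 - 9q}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chi}]
For $\eta N \geq 1$, consider
\[ F = \frac{1}{\pi} \int \! \bar u^2 \, dE = \frac{1}{N^2} \sum_{j,k} \frac{2\eta}{(\lambda_j - \lambda_k)^2 + 4\eta^2}, \qquad V(\eta) = \ee F. \]
Evaluating the $\tau$-integral in the definition of $\chi_N$ shows that
\[ \chi_N(s) = 4 N \eta_0 \left( V(\eta_0) - V(2\eta_0) \right), \qquad \eta_0 = \frac{s}{2N}. \]
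The two identities in~\eqref{eq:carre} give $\lcal \bar u^2 = (2 N^2 \eta^2)^{-1} \sum_x u_x r_x^2$, so
\[ -V^\prime(\eta) = \frac{\mean{u r^2}}{2 N \eta^2} - \sum_x \ee \, \acal_x F. \]
Since $\int \bar u \, dE = \pi$, Jensen's inequality and~\eqref{eq:ubar} imply $\ee F^2 \le C$. Changing one diagonal entry changes $\bar u$ by at most $2/(N\eta)$, and hence $F$ by at most $4/(N\eta)$. By Theorem~\ref{thm:invariance}, the last sum is therefore bounded in modulus by $C/(R\eta) + C N^{11/20}$. Integrating, we find
\[ \chi_N(s) = \int_{\eta_0}^{2\eta_0} \! \mean{u r^2} \frac{2 \eta_0 \, d\eta}{\eta^2} + \oh\left( \frac{s}{R} + \frac{s^2}{N^{9/20}} \right). \]
The integral is taken against a probability measure. Theorem~\ref{thm:single}, with $\varepsilon$ a small constant, shows that $c \le \mean{u r^2} \le 1 - c$ whenever $C/N \le \eta \le N^{-3/5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sc}]
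The rows of $H$ are almost surely square summable. Suppose that $\psi \in \ell^2$ solves $H \psi = \pm i \psi$. For every finitely supported $f \geq 0$, taking the imaginary part of $(f\psi)^* H \psi$ gives
\[ \sum_x f_x |\psi(x)|^2 \le \|[f,H]\| \, \|\psi\|^2. \]
The cutoffs $f_x = (1 - \log(1+|x|)/\log n)_+$ converge to one and satisfy $\ee \|[f,H]\|^2 \le C/\log n$. Along a subsequence the commutators tend to zero almost surely, so $\psi = 0$. This proves essential self-adjointness. It follows that the restrictions of $H$ to growing intervals converge in the strong resolvent sense.

Next, we compare $H$ with its restriction to $\Lambda = \{0, \dots, N-1\}$, which satisfies Assumption~\ref{assump}. For the moment, let $G$ be the resolvent on a finite interval $\Lambda^\prime \supset \Lambda$. Let $W$ consist of the entries that join $\Lambda$ to $\Lambda^\prime \setminus \Lambda$, and let $\hat G$ be the resolvent with $W$ removed. The resolvent identity and Gaussian integration by parts in $W$ give
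\[ \eta \, \ee \|G - \hat G\|^2 = \im \ee \tr (G^* W \hat G) = - \im \sum_e S_e \, \ee \tr (\Delta_e G^* \Delta_e \hat G G^*). \]
The sum runs over the pairs $e = \{x,y\}$ in $W$, so $\sum_e S_e \le C \log N$. With $\hat u_x = \im \hat G_{xx}$, the Ward identity yields $|G_{aa^\prime}| \le \sqrt{u_a/\eta}$ and $|(\hat G G^*)_{aa^\prime}| \le \sqrt{\hat u_a u_{a^\prime}}/\eta$. Each trace is therefore bounded by
\[ C \eta^{-3/2} \sqrt{u_x u_y (\hat u_x + \hat u_y)} \le C \eta^{-3/2} \left( u_x + u_y + u_y \hat u_x + u_x \hat u_y \right). \]
Because $x$ and $y$ lie on different sides of the cut, $\hat u_x$ does not depend on $H_{yy}$, and $\hat u_y$ does not depend on $H_{xx}$. By~\eqref{eq:wegner}, the expected energy integral of the last bracket is at most $C$. Choosing $\eta = N^{-3/5}$, we obtain
\[ \frac{\eta}{N} \sum_{x \in \Lambda} \int \! \ee \|(G - \hat G) \delta_x\|^2 \, dE \le C N^{-1/10} \log N. \]
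By Fatou's lemma, this also holds when $G$ is the resolvent of the infinite matrix, as we assume from now on.

Let $\hat r_x$ be defined by~\eqref{eq:rdef} with $\hat G$ in place of $G$, and fix a small $\delta > 0$. If $\|(G - \hat G)\delta_x\| \le \delta \|G \delta_x\|$, then $u_x \le 4 \hat u_x$ and $|r_x - \hat r_x| \le C \delta$. By the last display, the complementary set has vanishing $u$-weight as $N \to \infty$. The law of $G_{xx}$ does not depend on $x$, so Theorem~\ref{thm:single} implies
\begin{equation}\label{eq:infinite} \limsup_{N \to \infty} \, \ee \int \! u_0 \, \one\left\{ r_0 \notin (\varepsilon/2, 1 - \varepsilon^2/2) \right\} dE \le C \varepsilon^{1/20} \end{equation}
along $\eta = N^{-3/5}$, for every $\varepsilon > 0$.

At Lebesgue-almost every $E$, the function $G_{00}$ has a finite non-tangential limit, whose imaginary part is $\pi$ times the density of the absolutely continuous part of $\mu_0$. At such points, Cauchy's estimate gives $\eta G_{00}^\prime \to 0$. Hence $r_0 \to 0$ almost everywhere on the set where the density is positive. Fatou's lemma and~\eqref{eq:infinite} now show that the absolutely continuous part has expected mass at most $C \varepsilon^{1/20}$.

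At an atom $\lambda$, both $\eta u_0(\lambda + i\eta)$ and $\eta^2 |G_{00}^\prime(\lambda + i\eta)|$ converge to $\mu_0(\{\lambda\})$, so $r_0 \to 1$. By~\eqref{eq:transfer} and~\eqref{eq:infinite}, the pure point part also has expected mass at most $C \varepsilon^{1/20}$. Letting $\varepsilon \to 0$ shows that $\mu_0$, and hence every $\mu_x$, is almost surely singular continuous.
\end{proof}

\end{document}
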